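\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\df}{\operatorname{def}}

\title{Stable approximation of rotation relations\\ in arbitrary $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\theta$ be a real number. For any $\ep>0$, we construct finitely many relations on two unitaries $u,v$ which follow from $uv=e^{2\pi i\theta}vu$, which imply
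$$\|uv-e^{2\pi i\theta}vu\|<\ep,$$
and whose universal $C^*$-algebra is semiprojective. These relations are therefore stable in every unital $C^*$-algebra, with no trace, $K$-theory or injectivity condition.

It follows that $C(\T^2)$ and all rational rotation algebras are inductive limits of semiprojective $C^*$-algebras. We prove the same for $C(S^2)$, for all nonrational three-dimensional noncommutative tori and for the Baumslag--Solitar group $C^*$-algebras. This answers Blackadar's 1985 question on semiprojective approximation in these cases.
\end{abstract}

\section{Introduction}

A classical problem of operator theory is to decide whether an approximate solution of a relation lies close to an exact one. For two almost commuting self-adjoint matrices it does, by Lin's theorem \cite{Lin}. For two unitary matrices it need not, as Voiculescu showed \cite{Voi}. The winding number of Exel and Loring \cite{EL} explains this failure, and it is the only obstruction (\cite{ELP}, \cite{GL}).

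The \emph{rotation relation} with respect to $\theta\in\R$ is $uv=e^{2\pi i\theta}vu$, for unitaries $u$ and $v$. Its universal $C^*$-algebra is the rotation algebra $\mathcal A_\theta$, and $\mathcal A_0=C(\T^2)$. Hua and Lin obtained the following.

\begin{theorem}[\cite{HL}]\label{T_HL}
Let $|\theta|<\frac12$ and $\ep>0$. There is $\delta>0$ with the following property. Let $A$ be a unital simple separable $C^*$-algebra of tracial rank zero. If unitaries $u,v\in A$ satisfy $\|uv-e^{2\pi i\theta}vu\|<\delta$, and $\tau(\log(uvu^*v^*))=2\pi i\theta$ for all tracial states $\tau$, then $(u,v)$ is within $\ep$ of a pair satisfying the rotation relation.
\end{theorem}

Hua and Wang \cite{HW} treated three unitaries in simple $C^*$-algebras of tracial rank at most one, and also the purely infinite simple case. For degenerate parameters they need an injectivity condition as well. For recent results in matrix algebras, see \cite{ES} and \cite{Wil}.

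All these theorems restrict the ambient algebra, and most of them assume that an obstruction vanishes. The unconditional form of stability is Blackadar's \emph{semiprojectivity} \cite{Bla}. The algebra $C(\T^2)$ does not have it. Neither does the algebra of the softened relation $\|uv-e^{2\pi i\theta}vu\|\le\ep$, for any $\theta$ and any $\ep\in(0,2)$ (Example \ref{E_soft}). This leads to the following question.

\medskip\noindent
(\textbf{Q1}): \emph{Is there a relation, lying between the rotation relation and its softened version, which is stable in all $C^*$-algebras?}
\medskip

This is a case of a basic problem in the theory of stable relations, posed in \cite[4.4]{Bla}.

\medskip\noindent
(\textbf{Q2}): \emph{Is every separable $C^*$-algebra an inductive limit of semiprojective $C^*$-algebras?}
\medskip

For $\mathcal A_\theta$ with $\theta$ irrational, the answer to (Q2) is yes, since $\mathcal A_\theta$ is an $A\T$-algebra \cite{EE}. Loring and Shulman \cite{LS} answered it for cones. Thiel (\cite{Th1}, \cite{Th2}) showed that a positive answer is inherited under shape domination, and he settled the stabilized sphere $C_0(\R^2)\otimes\mathcal K$. To our knowledge, (Q2) has remained open for $C(\T^2)$ and for $C(S^2)$. Commutative building blocks cannot be used for these algebras, because $C(X)$ is semiprojective only if $\dim X\le1$ \cite{ST}. One-dimensional noncommutative CW complexes cannot be used either, because both algebras have stable rank two.

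In this paper we answer (Q1) for every $\theta$.

\begin{theorem}\label{T_A}
Let $\theta\in\R$ and $\ep>0$. There are $a_1,\dots,a_l,b_1,\dots,b_l\in C(\T)$ such that the relations
\begin{equation}\label{E_rel}
a_i(uvu^*)\,b_i(e^{2\pi i\theta}v)=0,\qquad i=1,\dots,l,
\end{equation}
on unitaries $u,v$ have the following properties.
\begin{enumerate}
\item[(1)] The rotation relation implies \eqref{E_rel}.
\item[(2)] The relations \eqref{E_rel} imply $\|uv-e^{2\pi i\theta}vu\|<\ep$.
\item[(3)] The universal $C^*$-algebra of \eqref{E_rel} is semiprojective. In particular, for any $\ep'>0$ there is $\delta>0$ such that, in any unital $C^*$-algebra, a pair of unitaries satisfying \eqref{E_rel} within $\delta$ is within $\ep'$ of a pair satisfying \eqref{E_rel} exactly.
\end{enumerate}
Moreover, $\mathcal A_\theta$ is the inductive limit of a sequence of such universal $C^*$-algebras, with surjective connecting maps.
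\end{theorem}

The construction works for a larger family of relations (Theorem \ref{T_main}), and it gives the following answer to (Q2).

\begin{theorem}\label{T_B}
Each of the following is an inductive limit of semiprojective $C^*$-algebras:
\begin{enumerate}
\item[(1)] $C(\T^2)$, and more generally $\mathcal A_\theta$ for every $\theta\in\R$;
\item[(2)] $C(S^2)$;
\item[(3)] the noncommutative torus $\mathcal A_\Theta$, for every nonrational real skew-symmetric $3\times3$ matrix $\Theta$, degenerate or not;
\item[(4)] the full $C^*$-algebra of the group $\langle u,v\mid uv^pu^{-1}=v^q\rangle$, for all nonzero integers $p,q$.
\end{enumerate}
\end{theorem}

We do not settle (Q2) in general. In particular, $C(\T^3)$ is not covered. Proposition \ref{P_T} shows that a positive answer for all algebras would need semiprojective algebras with $K_0$-group of infinite rank.

This paper is organized as follows. Section 2 collects the known results that we use. Section 3 shows that two close unitaries have exactly comparable spectral subspaces after a small conjugation. Section 4 introduces the interlacing relations. In Section 5 we prove that they define semiprojective algebras, and we deduce Theorem \ref{T_A}. Section 6 treats the sphere and the three-dimensional tori.

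\section{Preliminaries}

Ideals are closed and two-sided. The ideal generated by $r$ is denoted by $\langle r\rangle$.

\begin{definition}[\cite{Bla}]
A separable $C^*$-algebra $P$ is \emph{semiprojective} if the following holds. For any $C^*$-algebra $B$ and any increasing sequence of ideals $J_n$ with $J=\overline{\bigcup J_n}$, every homomorphism $P\to B/J$ lifts to $B/J_n$ for some $n$. If $P$ is unital, it is equivalent to require this for unital algebras and unital homomorphisms.

We write $\mathcal S$ for the class of inductive limits of sequences of semiprojective $C^*$-algebras.
\end{definition}

Let $\mathcal U_m$ be the universal unital $C^*$-algebra generated by the entries of a unitary $m\times m$ matrix.

\begin{theorem}[\cite{Bla}, \cite{Lor}]\label{T_known}
The algebras $\mathcal U_m$ and $C(X)$, for $X$ a finite graph, are semiprojective. The unital semiprojective algebras are closed under unital free products of two factors, finite direct sums, matrix algebras, and corners by full projections.
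\end{theorem}

\begin{theorem}[\cite{Th1}, \cite{Th2}]\label{T_Thiel}
The class $\mathcal S$ is closed under inductive limits of sequences. If $A$ is separable, $B\in\mathcal S$, and there are homomorphisms $\alpha\colon A\to B$ and $\beta\colon B\to A$ with $\beta\circ\alpha$ homotopic to $\mathrm{id}_A$, then $A\in\mathcal S$.
\end{theorem}

\begin{Notation}
For a unitary $v$ in a unital $C^*$-algebra $B$ and a Borel set $K\subset\T$, let $E_v(K)\in B^{**}$ be the spectral projection. Suppose that $a,b\in C(\T)$ are nonzero exactly on the open sets $O$ and $O'$. Then $E_v(O)E_w(O')=0$ if and only if $a(v)b(w)=0$.
\end{Notation}

\begin{remark}\label{R_ideal}
Let $F$ be a unital $C^*$-algebra, $r\in F$ and $r'\in\langle r\rangle$. For any $\ep>0$ there is $\delta>0$ such that $\|x(r)\|<\delta$ implies $\|x(r')\|<\ep$, for every homomorphism $x$ defined on $F$. To see this, approximate $r'$ by a finite sum of terms $crd$.
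\end{remark}

\section{Spectral subspaces of close unitaries}

In this section, distance on $\T$ is arc length.

\begin{definition}
Let $v,w$ be unitaries and $\eta>0$. We write $v\sim_\eta w$ if $E_v(K)E_w(L)=0$ for all closed sets $K,L\subset\T$ with $\dist(K,L)>\eta$.
\end{definition}

Equivalently, $E_v(K)\le E_w(K_\eta)$ for all closed $K$, where $K_\eta$ is the closed $\eta$-neighborhood of $K$. Hence $u\sim_\eta v$ and $v\sim_{\eta'}w$ imply $u\sim_{\eta+\eta'}w$.

Close unitaries need not satisfy $v\sim_\eta w$ for any $\eta<\pi$, since the products above are only small. The next result makes them vanish. It is in the spirit of Berg's technique \cite{Berg}, but it needs no projections in the algebra.

\begin{proposition}\label{P_core}
For any $\eta>0$ there are $\delta,C>0$ satisfying the following. Let $v,w$ be unitaries in a unital $C^*$-algebra $B$ with $\|v-w\|<\delta$. Then there is a self-adjoint $H\in\langle v-w\rangle$ such that
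$$\|H\|\le C\|v-w\|\quad\text{and}\quad e^{iH}ve^{-iH}\sim_\eta w.$$
\end{proposition}

\begin{proof}
We shall obtain $w$ from $v$ by two local perturbations followed by a conjugation. All constants below depend only on $\eta$.

Choose real functions $\rho_1,\dots,\rho_{2M}\in C^\infty(\T)$ with $\sum_j\rho_j^2=1$, supported in closed arcs $S_j$ of length less than $\eta/4$. We require that distinct arcs whose indices have the same parity be disjoint. For a unitary $u$ and a self-adjoint $Y$, put
$$T^u_0(Y)=\sum_{j\text{ even}}\rho_j(u)Y\rho_j(u),\qquad T^u_1(Y)=\sum_{j\text{ odd}}\rho_j(u)Y\rho_j(u).$$
Both are self-adjoint of norm at most $\|Y\|$. We claim that
\begin{equation}\label{E_local}
u\sim_{\eta/2}e^{iT^u_\nu(Y)}u\qquad\text{for }\nu=0,1\text{ and }\|Y\|<\eta/8.
\end{equation}
Let $u'=e^{iT_\nu^u(Y)}u$, and let $j$ run over the indices of parity $\nu$. The projections $Q_j=E_u(S_j)$ are mutually orthogonal. They commute with $u$ and $u'$, and $u'=u$ on $1-\sum_jQ_j$. Since $\|u'-u\|\le\|Y\|$, the spectrum of $u'$ on $Q_j$ lies within $\eta/4$ of $S_j$. So if $\dist(K,L)>\eta/2$, the product $E_u(K)E_{u'}(L)$ vanishes on each $Q_j$ and on $1-\sum_jQ_j$. This proves \eqref{E_local}.

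The smooth function $1-\sum_j\rho_j(x)\rho_j(y)$ vanishes on the diagonal of $\T^2$. Hence it equals $(1-x\bar y)k(x,y)$ with $k$ smooth. Write $k(x,y)=\sum c_{p,q}x^py^q$, where $\sum|c_{p,q}|<\infty$. Let $H(Y)$ be the real part of $\sum c_{p,q}v^pYv^q$. Then $H(Y)$ is real linear in $Y$, $\|H(Y)\|\le C_1\|Y\|$, and
\begin{equation}\label{E_lin}
H(Y)-vH(Y)v^*+T_0^v(Y)+T_1^v(Y)=Y.
\end{equation}
Define
$$v_1=e^{iT_0^v(Y)}v,\qquad v_2=e^{iT_1^{v_1}(Y)}v_1,\qquad \Phi(Y)=e^{iH(Y)}v_2e^{-iH(Y)}.$$
Note that the second perturbation is local with respect to $v_1$. By \eqref{E_local} we have $v\sim_\eta v_2$ when $\|Y\|<\eta/8$, and hence
\begin{equation}\label{E_Phi}
e^{iH(Y)}ve^{-iH(Y)}\sim_\eta\Phi(Y).
\end{equation}

It remains to solve $\Phi(Y)=w$. We have
$$\Phi(Y)v^*=e^{iH(Y)}\,e^{iT_1^{v_1}(Y)}\,e^{iT_0^v(Y)}\,e^{-ivH(Y)v^*}.$$
By \eqref{E_lin}, the four exponents add up to $i\big(Y+T_1^{v_1}(Y)-T_1^v(Y)\big)$. The Fourier coefficients of $\rho_j$ decay rapidly, so $Y\mapsto\rho_j(v_1)$ is Lipschitz. Thus $Y\mapsto T_1^{v_1}(Y)-T_1^v(Y)$ has Lipschitz constant at most $C_2\varrho$ on the ball $\|Y\|\le\varrho\le1$. The power series of the exponential and the logarithm now give $\varrho_0,C_3>0$ such that
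$$-i\log(\Phi(Y)v^*)=Y+R(Y)\qquad\text{for }\|Y\|\le\varrho_0.$$
Here $R(Y)$ is self-adjoint, $R(0)=0$, and $R$ has Lipschitz constant at most $C_3\varrho$ on the ball of radius $\varrho\le\varrho_0$.

Let $J=\langle v-w\rangle$ and $Z=-i\log(wv^*)\in J$. If $Y\in J$, then $\Phi(Y)-v\in J$, so $R(Y)\in J$. For small $\delta$ we have $\|Z\|\le2\|v-w\|$, and $Y\mapsto Z-R(Y)$ is a strict contraction of the ball of radius $2\|Z\|$ in the self-adjoint part of $J$ into itself. Its fixed point $Y$ satisfies $\Phi(Y)=w$. By \eqref{E_Phi}, $H=H(Y)$ has the required properties.
\end{proof}

\section{Interlacing relations}

Fix an integer $N\ge4$ and a real number $t_0$. In this section we identify $\R/N\Z$ with $\T$ by $t\mapsto e^{2\pi i(t+t_0)/N}$. An interval of length one then has arc length $2\pi/N$. For $j\in\Z/N\Z$ and $0<s<\frac14$, put
$$O_j(s)=(j-s,\ j+1+s),\qquad O'_j(s)=O_j(s)+\tfrac12.$$
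Call a pair $(j,k)$ \emph{distant} if $k\notin\{j-1,j\}$. In that case $O_j(s)$ and $O'_k(s)$ are separated by an interval of length at least $\frac12-2s$.

\begin{definition}\label{D_int}
A pair of unitaries $(v,w)$ is \emph{$s$-interlaced} (at level $N$) if
$$E_v(O_j(s))\,E_w(O'_k(s))=0\qquad\text{for all distant }(j,k).$$
Fix $a_{j,s},b_{k,s}\in C(\T)$ which are nonzero exactly on $O_j(s)$ and $O_k'(s)$, respectively, and put
$$\df_s(v,w)=\max\{\|a_{j,s}(v)b_{k,s}(w)\|:(j,k)\text{ distant}\}.$$
\end{definition}

Thus $(v,w)$ is $s$-interlaced if and only if $\df_s(v,w)=0$. The condition becomes stronger as $s$ increases.

Let $\chi_s\colon\T\to\T$ map $[j-s,j+s]$ affinely onto $[j-\frac12,j+\frac12]$, and be constant, equal to $j+\frac12$, on $[j+s,j+1-s]$. Put $\chi_s'(t)=\chi_s(t-\frac12)+\frac12$. Then
\begin{equation}\label{E_chi}
\chi_s^{-1}\big((j-\tfrac12,j+\tfrac32)\big)=O_j(s),\qquad (\chi'_s)^{-1}\big((k,k+2)\big)=O'_k(s).
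\end{equation}
Consider the staircase
$$\Gamma=\bigcup_j\Big([j-\tfrac12,j+\tfrac12]\times\{j\}\Big)\cup\bigcup_j\Big(\{j+\tfrac12\}\times[j,j+1]\Big)\subset\T^2.$$
The two coordinates of a point of $\Gamma$ differ by at most $\frac12$. The map sending a point to the midpoint of its coordinates is a homeomorphism $\Gamma\to\T$. We denote its inverse by $(\gamma,\gamma')$. Note that
\begin{equation}\label{E_Gamma}
\Gamma\cap\big((j-\tfrac12,j+\tfrac32)\times(k,k+2)\big)=\emptyset\qquad\text{for distant }(j,k).
\end{equation}

\begin{lemma}\label{L_stair}
If $(v,w)$ is $s$-interlaced, then $\chi_s(v)$ and $\chi_s'(w)$ commute, and their joint spectrum lies in $\Gamma$. Consequently $\|\chi_s(v)-\chi_s'(w)\|\le\pi/N$, and the unitary part $z$ of the invertible element $\chi_s(v)+\chi'_s(w)$ satisfies
$$\gamma(z)=\chi_s(v),\qquad\gamma'(z)=\chi_s'(w).$$
\end{lemma}

\begin{proof}
Let $p$ and $q$ be the spectral measures of $\chi_s(v)$ and $\chi'_s(w)$. For fixed $j$, the arcs $(k,k+2)$ with $(j,k)$ distant cover the complement of $[j,j+1]$. So \eqref{E_chi} gives
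$$p\big((j-\tfrac12,j+\tfrac32)\big)\le q([j,j+1]).$$
Divide $\T$ into the pieces $(j-\frac12,j+\frac12)$ and $\{j+\frac12\}$. Let $K$ be a nonempty Borel subset of one piece. Put $\Gamma(K)=\{j\}$ in the first case and $\Gamma(K)=[j,j+1]$ in the second. The inequality above, used for $j-1$ and $j$, yields
\begin{equation}\label{E_pq}
p(K)\le q(\Gamma(K)).
\end{equation}
Let $K,K'$ be two disjoint sets of this kind. Then $D=\Gamma(K)\cap\Gamma(K')$ has at most one point. By \eqref{E_pq}, for every Borel set $L$,
$$p(K)q(L)p(K')=p(K)q(L\cap D)p(K').$$
Either $L\cap D$ is empty, or the right-hand side equals $p(K)q(D)p(K')=p(K)p(K')=0$. By additivity, $p(K)q(L)p(K')=0$ for all disjoint Borel sets $K,K'$. Hence $p$ and $q$ commute, and \eqref{E_pq} places the joint spectrum in $\Gamma$. The remaining assertions follow by functional calculus on $\Gamma$.
\end{proof}

\begin{lemma}\label{L_compare}
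Let $0<s<\frac18$.
\begin{enumerate}
\item[(1)] If $v\sim_{\pi/(2N)}w$, then $(v,w)$ is $s$-interlaced.
\item[(2)] If $(v,w)$ is $s$-interlaced, then $v\sim_{3\pi/N}w$ and $\|v-w\|\le3\pi/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\frac12-2s>\frac14$. For (2), the definition gives
$$E_v([j,j+1])\le E_w([j-\tfrac12,j+\tfrac32])$$
for all $j$, whence $v\sim_{3\pi/N}w$. The maps $\chi_s$ and $\chi'_s$ move points by arc length at most $\pi/N$. The norm estimate therefore follows from Lemma \ref{L_stair}.
\end{proof}

Approximate interlacing can be corrected by a small conjugation, at the price of an arbitrarily small decrease of $s$.

\begin{proposition}\label{P_correct}
Let $0<s<s'<\frac14$ and $\ep>0$. There is $\delta>0$ satisfying the following. Let $B$ be a unital $C^*$-algebra, $J$ an ideal of $B$, and $v,w\in B$ unitaries. Suppose that $\df_{s'}(v,w)<\delta$ and that the image of $(v,w)$ in $B/J$ is $s'$-interlaced. Then there is a self-adjoint $H\in J$ with $\|H\|<\ep$ such that $(e^{iH}ve^{-iH},w)$ is $s$-interlaced.
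\end{proposition}

\begin{proof}
Write $\chi=\chi_{s'}$ and $\chi'=\chi'_{s'}$. Since $s<s'$, the closure of $\chi(O_j(s))$ is a compact subset of $(j-\frac12,j+\frac32)$. Likewise, the closure of $\chi'(O'_k(s))$ is a compact subset of $(k,k+2)$. Choose $\eta>0$ so that the closed $\eta$-neighborhoods of these compact sets still lie in the same open arcs.

Let $\delta_1>0$. If $\delta$ is small enough, then $\|\chi(v)-\chi'(w)\|<1$, and the unitary part $z$ of $\chi(v)+\chi'(w)$ satisfies
$$\|\gamma(z)-\chi(v)\|<\delta_1,\qquad\|\gamma'(z)-\chi'(w)\|<\delta_1.$$
Indeed, a sequence of counterexamples in algebras $B_n$ would define an $s'$-interlaced pair in $\prod B_n/\bigoplus B_n$ contradicting Lemma \ref{L_stair}. By the same lemma applied in $B/J$, both differences belong to $J$.

Take $\delta_1$ small and apply Proposition \ref{P_core} twice. We obtain unitaries $W_1,W_2\in1+J$, as close to $1$ as we wish, such that
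$$W_1\chi(v)W_1^*\sim_\eta\gamma(z),\qquad W_2\chi'(w)W_2^*\sim_\eta\gamma'(z).$$
By the choice of $\eta$,
\begin{align*}
W_1E_v(O_j(s))W_1^*&\le E_{\gamma(z)}\big((j-\tfrac12,j+\tfrac32)\big),\\
W_2E_w(O'_k(s))W_2^*&\le E_{\gamma'(z)}\big((k,k+2)\big).
\end{align*}
For distant $(j,k)$ the two projections on the right are orthogonal, by \eqref{E_Gamma}. So $(WvW^*,w)$ is $s$-interlaced, where $W=W_2^*W_1$. Put $H=-i\log W$.
\end{proof}

\section{Stability of rotation relations in arbitrary $C^*$-algebras}

We first outline the argument. Proposition \ref{P_correct} corrects an approximate solution, but it decreases $s$. This loss can be recovered in advance by a small homotopy which stretches the spectrum near the points where the arcs overlap. Together, the two moves give a short path from an approximate solution to an exact one. We show that the existence of such paths implies semiprojectivity.

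No such path exists for the soft rotation algebras of \cite{Exel} and \cite{Far}. The following example, which is presumably known, uses the invariant of Theorem \ref{T_HL}.

\begin{example}\label{E_soft}
For $0<\ep<2$, the universal $C^*$-algebra generated by unitaries with $\|uv-e^{2\pi i\theta}vu\|\le\ep$ is not semiprojective.
\end{example}

\begin{proof}
Write $\ep=|e^{2\pi ib}-1|$ with $0<b<\frac12$. Let $u_n,v_n$ be the generators of $\mathcal A_{\theta+b+1/n}$, and let $\tau$ denote the canonical trace. Semiprojectivity would give, for large $n$, exact solutions $(u_n',v_n')$ of the soft relation whose distance from $(u_n,v_n)$ tends to zero.

For a pair of unitaries put $c=e^{-2\pi i\theta}uvu^*v^*$. Along a smooth path of pairs with $-1\notin\mathrm{sp}(c)$, the derivative of $\tau(\log c)$ is $\tau(c^*\dot c)=0$. So $\frac1{2\pi i}\tau(\log c)$ takes the same value at the two pairs when $n$ is large. It equals $b+1/n$ at $(u_n,v_n)$, and it is at most $b$ at $(u_n',v_n')$. This is a contradiction.
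\end{proof}

In the next proof, a quasicentral approximate unit serves as the time parameter of a homotopy. This idea goes back to the lifting arguments of Loring and Shulman \cite{LS}. See also Blackadar's homotopy lifting theorem \cite{Bla2}.

\begin{lemma}\label{L_crit}
Let $F$ be a unital semiprojective $C^*$-algebra with a finite generating set $\mathcal F$, and let $r\in F$. For unital homomorphisms $x,y\colon F\to B$, put $d(x,y)=\max_{a\in\mathcal F}\|x(a)-y(a)\|$. Suppose that for any $\ep>0$ there is $\delta>0$ with the following property.

Whenever $J$ is an ideal of a unital $C^*$-algebra $B$, and $x\colon F\to B$ is a unital homomorphism with $x(r)\in J$ and $\|x(r)\|<\delta$, there is a point-norm continuous path $(x_t)_{0\le t\le1}$ of unital homomorphisms such that
$$x_0=x,\qquad x_1(r)=0,\qquad x_t(r)\in J\ \text{ and }\ d(x_t,x)<\ep\ \text{ for all }t.$$

Then $F/\langle r\rangle$ is semiprojective.
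\end{lemma}

\begin{proof}
Let $\ep,\delta,x$ and $(x_t)$ be as in the statement. We claim that for any $\delta'>0$ there is a unital homomorphism $y\colon F\to B$ with
\begin{equation}\label{E_improve}
y\equiv x\ \text{ modulo } J,\qquad d(y,x)<\ep,\qquad\|y(r)\|<\delta'.
\end{equation}
We may assume that $B$ is separable. Let $e=(e_n)$ be an approximate unit of $J$ which is quasicentral in $B$. Regard $B$ as the constant sequences, and put
$$D=B+\ell^\infty(J),\qquad Q=D/c_0(J)\subset\ell^\infty(B)/c_0(B).$$
In $Q$ the element $e$ commutes with $B$. So there is a unital homomorphism
$$\Lambda\colon C([0,1],B)\to Q,\qquad\Lambda(f\otimes b)=f(e)b.$$
It has the following two properties, which are checked on elementary tensors.
\begin{enumerate}
\item[(i)] The image of $\Lambda(g)$ in $D/\ell^\infty(J)=B/J$ is $g(0)+J$.
\item[(ii)] If $g$ takes values in $J$ and $g(1)=0$, then $\Lambda(g)=0$. Indeed, $f(e_n)b\to f(1)b$ for $b\in J$.
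\end{enumerate}
Compose the path, viewed as a homomorphism $F\to C([0,1],B)$, with $\Lambda$. We obtain $z\colon F\to Q$ with $d(z,x)<\ep$, and $z(r)=0$ by (ii). Since $F$ is semiprojective, $z$ lifts unitally to $D/\bigoplus_{n\le n_0}J$ for some $n_0$. The coordinates of the lift are unital homomorphisms $y_n\colon F\to B$, for $n>n_0$. They agree with $x$ modulo $J$ by (i). Also $\|y_n(r)\|\to0$ and $\limsup_nd(y_n,x)<\ep$. This proves \eqref{E_improve}.

Now choose $\delta_n\to0$ so that $\delta_n$ has the stated property for $\ep=2^{-n}$. Start from any $x$ with $x(r)\in J$ and $\|x(r)\|<\delta_1$. Apply \eqref{E_improve} repeatedly, with $\delta'=\delta_{n+1}$ at the $n$-th step. The resulting homomorphisms converge pointwise to a unital homomorphism $y$ with $y(r)=0$ and $y\equiv x$ modulo $J$.

Finally, let $\varphi\colon F/\langle r\rangle\to B/J$ be unital, where $J=\overline{\bigcup J_n}$. The composite $F\to B/J$ lifts to a unital $x\colon F\to B/J_n$ for some $n$, and $x(r)\in J/J_n$. After increasing $n$ we have $\|x(r)\|<\delta_1$. The previous paragraph, applied to the ideal $J/J_n$, gives a lift of $\varphi$.
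\end{proof}

\begin{definition}\label{D_Afg}
Let $X$ be a finite graph, and let $f_1,\dots,f_m,g_1,\dots,g_m\colon X\to\T$ be continuous maps which have an affine argument on each edge. Let $F$ be the unital free product of $C(X)$ and $\mathcal U_m$, and let $U\in M_m(F)$ be the canonical unitary. Put
$$V=\diag(f_1,\dots,f_m),\qquad V'=\diag(g_1,\dots,g_m).$$
We denote by $A(f,g)$ the quotient of $F$ by the relation $UVU^*=V'$.
\end{definition}

We can now prove the main theorem.

\begin{theorem}\label{T_main}
In the setting of Definition \ref{D_Afg}, let $N\ge4$. There are $t_0\in\R$ and $s\in(0,\frac18)$ such that the quotient $P_N$ of $F$ by the relations
$$(UVU^*,V')\ \text{ is $s$-interlaced at level }N$$
is semiprojective. Moreover, $A(f,g)=\varinjlim P_{6^n}$, with the canonical surjections as connecting maps.
\end{theorem}

\begin{proof}
Choose $t_0$ so that, in the coordinate of Section 4, no $f_i$ or $g_i$ takes a value in $\frac12\Z$ at a vertex of $X$. Then
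$$\Sigma=\bigcup_if_i^{-1}(\Z)\ \cup\ \bigcup_ig_i^{-1}(\Z+\tfrac12)$$
is a finite set of interior points of edges. Choose $\varrho>0$ so small that the intervals $I_\xi=[\xi-\varrho,\xi+\varrho]$, for $\xi\in\Sigma$, are disjoint and lie in the interiors of edges, and that each $f_i$ and $g_i$ varies by less than $\frac14$ on each of them.

For $0\le t\le1$, let $\psi_t$ be the following homeomorphism of $X$. It is the identity outside the intervals $I_\xi$. On the middle third of $I_\xi$ it is
$$\psi_t(y)=\xi+(1+t)(y-\xi),$$
and it is affine on each of the two remaining thirds. Thus $(\psi_t)$ is a homotopy with $\psi_0=\mathrm{id}$.

By compactness, we can choose $s\in(0,\frac18)$ with the following property. Every point $y$ with $f_i(y)$ within $2s$ of $\Z$ lies in the middle third of some $I_\xi$ with $f_i(\xi)\in\Z$. The same holds for $g_i$ and $\Z+\frac12$. We claim that
\begin{equation}\label{E_stretch}
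\begin{aligned}
\psi_t\big(f_i^{-1}(O_j(s))\big)&=f_i^{-1}\big(O_j((1+t)s)\big),\\
\psi_t\big(g_i^{-1}(O'_k(s))\big)&=g_i^{-1}\big(O'_k((1+t)s)\big).
\end{aligned}
\end{equation}
Consider the first identity. Outside the intervals $I_\xi$, the two preimages coincide and $\psi_t$ is the identity. If $f_i(\xi)\notin\Z$, then $I_\xi$ is contained in both preimages or is disjoint from both. If $f_i(\xi)\in\Z$, then $f_i$ is affine and nonconstant on $I_\xi$. In that case the preimages either both miss $I_\xi$, or meet it in intervals which contain the same end of $I_\xi$. Their other endpoints lie in the middle third, and $\psi_t$ maps the first to the second. The proof for $g_i$ is the same.

For $0<\sigma<\frac14$, let $r_\sigma\in F$ be the sum of the elements $y^*y$, where $y$ runs over the entries of the matrices $a_{j,\sigma}(UVU^*)b_{k,\sigma}(V')$ with $(j,k)$ distant. Then $P_N=F/\langle r_s\rangle$, and $r_s\in\langle r_\sigma\rangle$ for $\sigma\ge s$. Let $\alpha_t$ be the automorphism of $F$ which fixes the entries of $U$ and sends $h\in C(X)$ to $h\circ\psi_t$. By \eqref{E_stretch},
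$$E_{\alpha_t(V)}\big(O_j((1+t)s)\big)=E_V(O_j(s)),\qquad E_{\alpha_t(V')}\big(O'_k((1+t)s)\big)=E_{V'}(O'_k(s)).$$
Therefore
\begin{equation}\label{E_gain}
\alpha_t(r_{(1+t)s})\in\langle r_s\rangle,\qquad\text{and hence also}\qquad\alpha_t(r_s)\in\langle r_s\rangle.
\end{equation}

We verify the hypothesis of Lemma \ref{L_crit} for $r=r_s$. The algebra $F$ is semiprojective by Theorem \ref{T_known}. Let $\mathcal F$ consist of finitely many generators of $C(X)$ and the entries of $U$. Given $\ep>0$, choose $t_1\in(0,1]$ such that $d(\alpha_t,\mathrm{id}_F)<\ep$ for $0\le t\le t_1$. Put $s'=(1+t_1)s<\frac14$.

Let $x\colon F\to B$ be unital, with $x(r_s)\in J$ and $\|x(r_s)\|<\delta$. The first part of our path is $x\circ\alpha_t$, for $0\le t\le t_1$. Along it, $r_s$ is mapped into $J$, by \eqref{E_gain}. Let $x'=x\circ\alpha_{t_1}$, and put
$$v=x'(UVU^*),\qquad w=x'(V')\qquad\text{in }M_m(B).$$
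By \eqref{E_gain}, this pair is $s'$-interlaced modulo $M_m(J)$. By \eqref{E_gain} and Remark \ref{R_ideal}, $\df_{s'}(v,w)$ is as small as we wish if $\delta$ is small, uniformly in $B$, $J$ and $x$. So Proposition \ref{P_correct} gives a self-adjoint $H\in M_m(J)$ with $\|H\|<\ep$ such that $(e^{iH}ve^{-iH},w)$ is $s$-interlaced.

In the second part of the path we keep $x'|_{C(X)}$ fixed and send $U$ to $e^{i\lambda H}x(U)$, for $0\le\lambda\le1$. This part is constant modulo $J$, and it ends at a homomorphism which annihilates $r_s$. The whole path stays within $\ep$ of $x$. By Lemma \ref{L_crit}, $P_N$ is semiprojective.

Write $P_N=F/I_N$, and let $I$ be the kernel of $F\to A(f,g)$. By Lemma \ref{L_compare}(2), the relations of $P_{6N}$ imply $UVU^*\sim_{\pi/(2N)}V'$. By Lemma \ref{L_compare}(1), this implies the relations of $P_N$, whatever $t_0$ and $s$ were chosen at the two levels. So $I_N\subset I_{6N}$. Part (1) also gives $I_N\subset I$. Finally, $\|UVU^*-V'\|\le3\pi/N$ in $M_m(P_N)$, by part (2). Hence $\bigcup_nI_{6^n}$ is dense in $I$.
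\end{proof}

\begin{proof}[Proof of Theorem \ref{T_A} and of Theorem \ref{T_B}(1) and (4)]
Take $X=\T$, $m=1$, $f(z)=z$ and $g(z)=e^{2\pi i\theta}z$. Then $F$ is generated by two free unitaries $u=U$ and $v=V$, and $A(f,g)=\mathcal A_\theta$. The relations of $P_N$ have the form \eqref{E_rel}. They imply $\|uv-e^{2\pi i\theta}vu\|\le3\pi/N$, so it suffices to take $N>3\pi/\ep$. The last assertion of (3) is the usual consequence of semiprojectivity, obtained by lifting from $\prod B_n/\bigoplus B_n$.

For the Baumslag--Solitar groups, take $f(z)=z^p$ and $g(z)=z^q$.
\end{proof}

\section{The sphere and three-dimensional noncommutative tori}

\begin{theorem}\label{T_sphere}
$C(S^2)$ is an inductive limit of semiprojective $C^*$-algebras.
\end{theorem}

\begin{proof}
Take $X=[0,1]$ with coordinate function $h$, take $m=2$, and let $V=V'=\diag(e^{2\pi ih},1)$. By Theorem \ref{T_main}, the algebra $A=A(f,g)$ belongs to $\mathcal S$. We show that it homotopy dominates $C(S^2)$.

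View $S^2$ as $[0,1]\times\T$ with each boundary circle collapsed to a point, and write its points as $(t,\zeta)$. Then $C(S^2)$ is the universal unital $C^*$-algebra generated by a positive contraction $t$ and a normal element $y$ which commute and satisfy $y^*y=t(1-t)$. Here $y=\sqrt{t(1-t)}\,\zeta$.

In $M_2(A)$, the matrix $U$ commutes with every continuous function of $V$. So it commutes with $\diag(\kappa(h),0)$ for all $\kappa\in C_0((0,1))$. This means that
$$\kappa(h)U_{11}=U_{11}\kappa(h),\qquad\kappa(h)U_{12}=0,\qquad U_{21}\kappa(h)=0.$$
Put $c=\sqrt{h(1-h)}$ and $y_0=cU_{11}=U_{11}c$. Since $U$ is unitary,
$$y_0^*y_0=c(1-U_{21}^*U_{21})c=c^2,\qquad y_0y_0^*=c(1-U_{12}U_{12}^*)c=c^2.$$
Also $hy_0=(hc)U_{11}=U_{11}(ch)=y_0h$. So there is a unital homomorphism $\alpha\colon C(S^2)\to A$ with $\alpha(t)=h$ and $\alpha(y)=y_0$.

Let $\mu\colon[0,1]\to[0,1]$ be continuous and nondecreasing, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Let $\lambda(t)=\min\{1,3t,3-3t\}$. Define $\beta\colon A\to C(S^2)$ by
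$$\beta(h)=\mu(t),\qquad\beta(U)=\begin{pmatrix}\lambda\zeta&\sqrt{1-\lambda^2}\\-\sqrt{1-\lambda^2}&\lambda\bar\zeta\end{pmatrix}.$$
This matrix is unitary and continuous on $S^2$. It commutes with $\beta(V)$: it is diagonal where $\lambda=1$, and $\beta(V)=1$ where $\lambda<1$. So $\beta$ is well defined.

The composite $\beta\circ\alpha$ is induced by the map $(t,\zeta)\mapsto(\mu(t),\zeta)$, which is homotopic to the identity of $S^2$. Theorem \ref{T_Thiel} completes the proof.
\end{proof}

\begin{corollary}\label{C_AH}
Let $A$ be an inductive limit of finite direct sums of algebras $pM_k(C(Y))p$, where $p$ is a projection and $Y$ is $\T$ or $\T^2$. Then $A\in\mathcal S$.
\end{corollary}

\begin{proof}
In both cases $C(Y)=\varinjlim P_n$, with $P_n$ unital and semiprojective and with unital connecting maps. A nonzero projection $p\in M_k(C(Y))$ is full. Up to equivalence it comes from a projection in some $M_k(P_n)$, whose images $p_n$ are full for all large $n$. So $pM_k(C(Y))p\cong\varinjlim p_nM_k(P_n)p_n$. These corners, and their finite direct sums, are semiprojective by Theorem \ref{T_known}. Now apply Theorem \ref{T_Thiel}.
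\end{proof}

\begin{proof}[Proof of Theorem \ref{T_B}(3)]
We use the structure theory recalled in \cite[Section 5]{HW}. The algebra $\mathcal A_\Theta$ is isomorphic to a corner of a matrix algebra over $\mathcal A_{\Theta'}\otimes C(\T^{3-l})$, where $\Theta'$ is a nondegenerate $l\times l$ matrix and $0\le l\le3$. The case $l=1$ cannot occur, and $l=0$ occurs only for rational $\Theta$. So $l\ge2$, and $\mathcal A_{\Theta'}$ is an inductive limit of finite direct sums of matrix algebras over $C(\T)$ (\cite{EE}, \cite{Phi}). Since $3-l\le1$, Corollary \ref{C_AH} applies to $\mathcal A_\Theta$.
\end{proof}

\begin{remark}
Our proof does not extend to $C(\T^3)$. There, one unitary would have to be corrected with respect to two others at once, and the conjugation in Proposition \ref{P_correct} for one of them need not preserve exact interlacing with the other. Whether $C(\T^n)\in\mathcal S$ for $n\ge3$ remains open, as does the case of surfaces of higher genus.
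\end{remark}

For some nonnuclear algebras there is a constraint of a different kind. The following applies, for instance, to $G=SL_3(\Z)$.

\begin{proposition}\label{P_T}
Let $G$ be a countable group with property (T) which has infinitely many inequivalent finite-dimensional irreducible unitary representations. If $C^*(G)=\varinjlim A_n$, then $K_0(A_n)$ has infinite rank for all large $n$.
\end{proposition}

\begin{proof}
Let $p\in C^*(G)\otimes_{\max}C^*(G)$ be the image of the Kazhdan projection under $g\mapsto g\otimes g$. Maximal tensor products commute with inductive limits. So for large $n$ there is a projection $q\in A_n\otimes_{\max}C^*(G)$ whose image is equivalent to $p$.

For a finite-dimensional irreducible representation $\pi$, put $q_\pi=(\mathrm{id}\otimes\bar\pi)(q)$. This is a projection in a matrix algebra over $A_n$. Let $\sigma$ be another such representation, pulled back to $A_n$. The rank of $\sigma(q_\pi)$ is the dimension of the space of invariant vectors of $\sigma\otimes\bar\pi$. It is $1$ if $\sigma\cong\pi$ and $0$ otherwise. So the classes $[q_\pi]$ are linearly independent.
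\end{proof}

\end{document}
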